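# Homotopy solvability of finite H-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study iterated Samelson products on a connected, homotopy-associative, finite H-space $X$, and prove that $X$ is always homotopy solvable: the derived length of the group $[Z,X]$ has a bound which does not depend on $Z$. The stronger statement that $X$ is homotopy nilpotent, conjectured by Hopkins, is known to be false. As special cases, the exceptional Lie groups are homotopy solvable, and so are their gauge groups over finite complexes.

## 1 Introduction

By an *H-group* we mean a homotopy-associative H-space $X$ with a homotopy inverse, and we call it *finite* if it has the homotopy type of a finite complex. For every space $Z$, the set $[Z,X]$ of pointed homotopy classes is a group. If these groups are nilpotent, of class bounded independently of $Z$, then $X$ is *homotopy nilpotent*. If they are solvable, of derived length bounded independently of $Z$, then $X$ is *homotopy solvable*. Background on both notions is given in [1] and [27, §2.6].

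When $X$ is connected and $Z$ is finite-dimensional, $[Z,X]$ is nilpotent of class at most $\dim Z$, so the difficulty lies in the uniformity. We are concerned with the following problem: decide whether every connected finite H-group is homotopy solvable.

Hubbuck [10] showed that a connected finite H-space is homotopy commutative only if it is equivalent to a torus. In 1976, Zabrodsky [27, §2.6] proved that $\mathrm{SU}(n)$, $\mathrm{Sp}(n)$ and $\mathrm{SO}(2n+1)$ are homotopy solvable. This property passes to locally isomorphic connected groups, and to subgroups whose coset space is a sphere, which accounts for the other classical groups and for $G_2$.

Hopkins [8] then used the nilpotence theorem to show that connected finite H-groups with torsion-free homology are homotopy nilpotent, and conjectured that the hypothesis on torsion is unnecessary. The conjecture was refuted by Rao [20]. By work of Yagita [26] and Rao [21], a compact connected Lie group with torsion in its homology is never homotopy nilpotent. Solvability is the form of the conjecture which survives these counterexamples. To our knowledge, it has remained open even for $F_4$, $E_6$, $E_7$ and $E_8$.

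In this paper, we solve the problem in general. Our argument has a parallel in the method by which Rea [23] controls Samelson products on $\mathrm{PU}(p)$. He compares the group with its universal cover, works one prime at a time, and uses the decomposition of Kishimoto and Kono [13] to isolate a factor which carries the truncated polynomial part of the cohomology. That factor is then treated separately from the spheres. A general finite H-group is not known to admit such a decomposition, but we show that the same separation can be made in the bar spectral sequence for Morava K-theory. The truncated polynomial part gives rise to a finite group scheme, and the main step is to prove that this group scheme is solvable.

Define iterated Samelson products by $s_0=1_X$ and
$$s_{j+1}=\langle s_j,s_j\rangle\colon X^{\wedge 2^{j+1}}\longrightarrow X.$$
Our first result, proved in Section 4, is the following.

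**Theorem 1.** *Let $X$ be a simply-connected finite H-group, let $p$ be a prime, and let $\beta$ be an integer with $\dim H_*(X;\mathbb F_p)\le 2^\beta$. Then $s_{(\beta+1)^2}$ induces the zero map in reduced $K(n)$-homology at $p$, for every $1\le n\le\infty$.*

Here $K(\infty)$ is mod $p$ homology. Combining Theorem 1 with the reductions of Section 2, we obtain our main result.

**Theorem 2.** *Every connected finite H-group $X$ is homotopy solvable. More precisely, let $\beta$ be an integer such that the universal cover satisfies $\dim H_*(\widetilde X;\mathbb F_p)\le 2^\beta$ for all primes $p$. Then there is an integer $c$ such that, for every $Z$, the $((\beta+1)^2+1)$-th derived subgroup of $[Z,X]$ is nilpotent of class at most $c$.*

The proof does not assume that $X$ is a loop space, and uses no classification. For Lie groups, it has the following consequences.

**Theorem 3.** *Let $G$ be a compact Lie group. Then*

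*(a) $G$ is homotopy solvable if, and only if, $\pi_0(G)$ is solvable;*

*(b) if $\pi_0(G)$ is solvable, then the gauge group of any principal $G$-bundle over a finite complex is homotopy solvable.*

Two ideas in the proof come from earlier work. The passage from Morava K-theory back to homotopy classes (Lemma 2) is a relative version of Hopkins' criterion [8]. The adjoint action on the loop space, on which Section 3 is based, was related to torsion by Kono and Kozima [14]. Since the integer $c$ comes from the nilpotence theorem, we have no estimate for it.

## 2 Homotopy solvability of H-groups

### 2.1 Notation

All spaces are pointed and have the homotopy type of CW-complexes. For maps $f\colon A\to X$ and $g\colon B\to X$ into an H-group, the Samelson product $\langle f,g\rangle\colon A\wedge B\to X$ is the class which pulls back to the commutator of $f\circ\mathrm{pr}_1$ and $g\circ\mathrm{pr}_2$ on $A\times B$.

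We write $\Gamma^{(j)}$ for the $j$-th derived subgroup of a group $\Gamma$, and $\operatorname{sol}X$ for the supremum of the derived lengths of the groups $[Z,X]$. The group $[Z,X]^{(j)}$ is generated by classes which factor through $s_j$. Conversely, the pullback of $s_j$ to the product $X^{2^j}$ lies in $[X^{2^j},X]^{(j)}$.

We shall twice use the following fact.

$(\star)$ *Suppose that a group of automorphisms of a module preserves a finite filtration with at most $2^\beta$ non-zero quotients, and acts trivially on these quotients. Then its derived length is at most $\beta$.*

Indeed, if $J$ consists of the endomorphisms which raise the filtration, then $J^{2^\beta}=0$, and commutators of elements of $1+J^a$ lie in $1+J^{2a}$.

### 2.2 Reduction to Morava K-theory

We begin by comparing $X$ with its universal cover $q\colon\widetilde X\to X$.

**Lemma 1.** *If $X$ is a connected finite H-group, then $\widetilde X$ is a finite H-group, and $[Z,X]^{(1)}$ lies in the image of the homomorphism $q_*\colon[Z,\widetilde X]\to[Z,X]$.*

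*Proof.* The multiplication, the inverse and the homotopies relating them lift to $\widetilde X$. The homology of $\widetilde X$ is finitely generated over the Noetherian ring $\mathbb Z[\pi_1(X)]$. As $X$ is an H-space, $\pi_1(X)$ acts trivially on it. Hence $H_*(\widetilde X)$ is finitely generated over $\mathbb Z$, and the simply-connected space $\widetilde X$ is equivalent to a finite complex.

The image of $q_*$ is the kernel of the homomorphism $[Z,X]\to H^1(Z;\pi_1(X))$, whose target is abelian. ∎

**Lemma 2.** *Let $X$ be a finite H-group and $A$ a connected finite complex. Suppose that $f\colon A\to X$ induces zero in reduced rational homology, and in reduced $K(n)$-homology for all primes and all $1\le n\le\infty$. Then there is an integer $c$ such that, for every $Z$, the classes which factor through $f$ generate a subgroup of $[Z,X]$ which is nilpotent of class at most $c$.*

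*Proof.* By the nilpotence theorem [9, Theorem 3], a map from a finite spectrum to a $p$-local spectrum is smash nilpotent if it is zero in $K(n)$-homology for all $0\le n\le\infty$. The stable class of $f$ has finite order, so only finitely many primes are involved. Thus some smash power $f^{\wedge N}$ is stably null, and $\Sigma^lf^{\wedge N}\simeq *$ for some $l\ge1$.

For a map $g$ into $X$, write $\operatorname{ad}(g)=\langle f,g\rangle$. The map $\operatorname{ad}^N(g)$ factors through $f^{\wedge N}\wedge g$. It is therefore null whenever the domain of $g$ is an $l$-fold suspension.

Give $A$ a cell structure with one vertex. Put $Y=A^{\wedge l}$, with skeleta $Y_i$, and $g=\operatorname{ad}^{l-1}(f)\colon Y\to X$. We claim that
$$g_i=\operatorname{ad}^{N(i-l+1)}(g)\colon B_i\wedge Y\longrightarrow X,\qquad B_i=A^{\wedge N(i-l+1)},$$
is null on $B_i\wedge Y_i$ for all $i\ge l-1$. This holds for $i=l-1$, since $Y_{l-1}$ is a point. If it holds for $i-1$, then the restriction of $g_{i-1}$ to $B_{i-1}\wedge Y_i$ factors through $B_{i-1}\wedge(Y_i/Y_{i-1})$. This space is an $l$-fold suspension, so applying $\operatorname{ad}^N$ proves the claim for $i$.

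Taking $i\ge\dim Y$ gives $\operatorname{ad}^c(f)\simeq *$ for some $c$. Hence all commutators $[h_0,[h_1,\dots,[h_{c-1},h_c]\dots]]$ in the given generators vanish, which proves the lemma. ∎

## 3 The adjoint action on the loop space

From here until the end of the proof of Theorem 1, we fix $X$, $p$ and $\beta$ as in that theorem, together with $1\le n\le\infty$. We write $k=\mathbb F_p$, and denote the multiplication of $X$ by $\mu$.

Let $K_*(Y)$ be $K(n)_*(Y)$, with $v_n$ set equal to $1$ if $n<\infty$, regarded as a $k$-vector space graded by parity. Let $K^*(Y)$ be its linear dual. The Künneth isomorphism provides associative cross and cup products, and the Atiyah–Hirzebruch spectral sequence gives $\dim K^*(X)\le2^\beta$.

For $p=2$, the cup product need not be commutative. However, $K(n)$ is an associative $MU$-ring spectrum [25]. Reduction from $MU$ therefore respects products and, for a finite complex $A$, the image $L_A$ of $MU^{\mathrm{even}}(A)$ is a central subalgebra of $K^*(A)$. Every use of commutativity below concerns classes which come from $MU$.

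We take $\Omega X$ to be the monoid of Moore loops.

**Lemma 3.** *The $MU_*$-module $MU_*(\Omega X)$ is free on generators of even degree. The Hopf algebra*
$$C=K_*(\Omega X)=k\otimes_{MU_*}MU_*(\Omega X)$$
*is commutative, finitely generated as an algebra, and concentrated in even parity.*

*Proof.* The loop space theorem of Lin [15, 16] and Kane [12] states that the loop space of a simply-connected finite H-space has torsion-free homology. (For Lie groups this is due to Bott.) By Hopf's theorem, the rational homology of $\Omega X$ lies in even degrees, and hence so does the integral homology. Thus the Atiyah–Hirzebruch spectral sequences for $MU_*(\Omega X)$ and $K(n)_*(\Omega X)$ collapse. As $X$ is an H-space, $\Omega X$ is homotopy commutative.

Since $X$ has finite category, $H_*(\Omega X;k)$ has finite depth [6]. A connected cocommutative Hopf algebra of finite type and finite depth which is nilpotent, and in particular one which is commutative, is finitely generated [7]. Lifts of the generators of $H_*(\Omega X;k)$ generate $C$. ∎

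Consider the conjugation map
$$\operatorname{Ad}=\mathrm{pr}_1\cdot\mathrm{pr}_2\cdot\mathrm{pr}_1^{-1}\in[X\times X,X].$$
For any $A$, the subspace $A\times *$ is a retract of $A\times X$. Hence a class in $[A\times X,X]$ which is null on $A\times *$ factors uniquely through $A_+\wedge X$. We may therefore represent $\operatorname{Ad}$ by a family of pointed self-maps of $X$, parametrised by $X$. The relation
$$\operatorname{Ad}\circ(\mu\times1)\simeq\operatorname{Ad}\circ(1\times\operatorname{Ad})$$
then holds through such families. Looping gives a homotopy action
$$\alpha\colon X\times\Omega X\longrightarrow\Omega X$$
by homomorphisms of monoids.

Choose a homogeneous basis $\{c_i\}$ of $MU_*(\Omega X)$, with dual classes $c_i^*$, and write
$$\alpha^*(c_i^*)=\sum_j a_{ij}\times c_j^*,\qquad a_{ij}\in MU^{|c_i|-|c_j|}(X).$$
For each $j$, only finitely many $a_{ij}$ are non-zero, since $X$ is finite. Let $R\subset L_X$ be the subalgebra generated by the images of the $a_{ij}$.

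**Lemma 4.** *(a) The algebra $R$ is a finite-dimensional, local, commutative Hopf algebra with coproduct $\mu^*$. The group scheme $\mathcal H=\operatorname{Spec}R$ acts on $C$ by Hopf algebra automorphisms, through the matrix $(a_{ij})$.*

*(b) For a finite complex $A$, the rule $f\mapsto f^*|_R$ defines a homomorphism*
$$\chi_A\colon[A,X]\longrightarrow\mathcal H(L_A).$$

*(c) The map $\operatorname{Ad}^*$ sends $R$ into $R\otimes R$, and represents the conjugation action of $\mathcal H$ on itself.*

*Proof.* As $\alpha$ is a homotopy action, we have $\mu^*(a_{ij})=\sum_l a_{il}\times a_{lj}$, and $(a_{ij})$ restricts to the identity matrix at the basepoint. Hence $R$ is a bialgebra and $C$ is an $R$-comodule.

The augmentation ideal $\overline R$ is nilpotent, because $X$ is connected and finite. So the identity of $R$ differs from the convolution unit by a convolution-nilpotent map, and is therefore convolution-invertible. This gives the antipode. The action on $C$ respects the product and coproduct because $\alpha$ is a family of homomorphisms. This proves (a).

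Part (b) follows from $f\cdot g=\mu\circ(f,g)$. For (c), apply (b) with $A=X\times X$ to the definition of $\operatorname{Ad}$. ∎

We now filter $X\simeq B\Omega X$ by the skeleta $B_s$ of the bar construction, and put
$$F^s=\ker\bigl(K^*(X)\to K^*(B_{s-1})\bigr).$$
The homology spectral sequence of this filtration [24, 22] converges, since the filtration is exhaustive and bounded below. Its dual has
$$E_1^s=\operatorname{Hom}(\overline C^{\otimes s},k),\qquad E_2^s=\operatorname{Ext}_C^s(k,k),\qquad E_\infty^s=F^s/F^{s+1},$$
where $\overline C$ is the augmentation ideal, and $F^s=0$ for large $s$. We refer to $s$ as the *degree*, and record three properties.

**(S1)** The group $E_r^s$ has the parity of $s$. Hence $d_r=0$ for $r$ even.

**(S2)** For $r\ge2$, the page $E_r$ is a differential graded Hopf algebra. Indeed, the inclusions $B_i\times B_j\subset B_{i+j}(\Omega X\times\Omega X)$ and the Künneth isomorphism identify the spectral sequence of $X\times X$ with $E_r\otimes E_r$ for $r\ge2$. The diagonal and $\mu$ then induce a product and a coproduct, for which $d_r$ is a derivation and a coderivation. On $E_2$, these are the Yoneda product and the dual of the shuffle product. Moreover, $\mu^*F^s\subset\sum_iF^i\otimes F^{s-i}$, and $\mu^*$ induces the coproduct of $E_\infty$.

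**(S3)** Let $A$ be a finite complex and $f\colon A\to X$ a map. The family $\operatorname{Ad}_f=\operatorname{Ad}\circ(f\times1)$ acts on the bar construction and preserves each $B_s$. It therefore induces maps
$$E_r\longrightarrow K^*(A)\otimes E_r,$$
which for $r=\infty$ are induced by $\operatorname{Ad}_f^*$. For $r=1$, the map is given by the diagonal action of the point $\chi_A(f)$ on $\overline C^{\otimes s}$, as one sees by computing in $MU$. In particular, for $f=1_X$ these maps take values in $R\otimes E_r$.

## 4 Samelson products on finite H-spaces

Our first aim is to separate the truncated polynomial part of $E_\infty$ from the exterior part. Let $T\subset E_2^2$ be the space of primitives of degree $2$, and let $S\subset E_2$ be the subalgebra generated by $T$.

**Lemma 5.** *(a) The Hopf algebra $E_2$ is graded-commutative, and $E_2^1$ and $T$ are finite-dimensional. The algebra $S$ is polynomial on $T$, the algebra $E_2$ is free over $S$, and $E_2\otimes_Sk=\Lambda(E_2^1)$.*

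*(b) If $\delta$ is a derivation of $C$ with values in $\overline C$, then the induced endomorphism of $E_2$ vanishes on $S$.*

*Proof.* We use the structure theorem for group schemes of finite type over a perfect field [4, III, §3, 6]. By Lemma 3, it shows that the completion of $C$ at $\overline C$ has the form
$$\widehat C\cong k[[z_1,\dots,z_e]]/(z_1^{q_1},\dots,z_l^{q_l}),$$
where $l\le e$ and each $q_i>1$ is a power of $p$. Replacing $C$ by $\widehat C$ does not change $\operatorname{Tor}(k,k)$ or $\operatorname{Ext}(k,k)$, and $\delta$ extends to $\widehat C$.

It follows that $E_2$ is a tensor product of primitively generated Hopf algebras, one for each variable. The factor corresponding to $z_i$ is
$$\Lambda(\xi_i)\ \text{ if } i>l,\qquad \Lambda(\xi_i)\otimes k[t_i]\ \text{ if } q_i>2,\qquad k[\xi_i]\ \text{ if } q_i=2,$$
where $\xi_i$ has degree $1$ and $t_i$ has degree $2$. In the last case, put $t_i=\xi_i^2$. The $t_i$ then form a basis of $T$, and (a) follows.

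For (b), let $\delta$ act on the bar complex by the Leibniz rule. This action is a derivation of the shuffle product, and its dual is a derivation of the Yoneda product. Now $T$ is the annihilator of the decomposables in $\operatorname{Tor}_2$. So it suffices to show that $\delta$ maps $\operatorname{Tor}_2$ into the decomposables.

Modulo decomposables, $\operatorname{Tor}_2$ is spanned by the cycles $[z^{q-1}|z]$ with $(z,q)=(z_i,q_i)$ and $i\le l$. Put $w=\delta z$, which lies in the augmentation ideal. With the convention $\partial[a|b|c]=-[ab|c]+[a|bc]$, we have, for $q>2$,
$$\delta[z^{q-1}|z]=-[z^{q-2}w|z]+[z^{q-1}|w]=\partial\bigl([z^{q-2}|w|z]-[z^{q-2}|z|w]\bigr).$$
For $q=2$, we have $\delta[z|z]=[w|z]+[z|w]$, which is the shuffle product of $[w]$ and $[z]$. ∎

The next argument is of a kind introduced by Browder [2] and Clark [3]. It uses the following fact [18, §4]. If $S'$ is a Hopf subalgebra of a connected commutative graded Hopf algebra $E$, and $\pi\colon E\to E\otimes_{S'}k$ is the quotient map, then
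$$S'=\{x\in E\mid(1\otimes\pi)\Delta x=x\otimes1\}.\tag{1}$$

**Lemma 6.** *The elements of $S$ are permanent cycles. If $S_\infty$ denotes their image in $E_\infty$, then $E_\infty\otimes_{S_\infty}k=\Lambda(E_\infty^1)$.*

*Proof.* We show by induction on $r\ge2$ that $S$ survives to $E_r$, and that its image $S_r$ has the following properties.

(i) For some basis $t_1,\dots,t_l$ of $T$, some $m\le l$, and some powers $b_i$ of $p$ with $2b_i\le r$, we have
$$S_r=k[t_1,\dots,t_l]/(t_1^{b_1},\dots,t_m^{b_m}).$$

(ii) The algebra $E_r$ is free over $S_r$, and $E_r\otimes_{S_r}k=\Lambda(E_r^1)$.

The case $r=2$ is Lemma 5(a). By (S1), we need only pass from $r$ to $r+1$ when $r$ is odd.

The exterior algebra in (ii) has no primitives of degree greater than $1$. By (1), every primitive of $E_r$ of degree greater than $1$ therefore lies in $S_r$. Such a primitive is a linear combination of elements $t_i^{p^j}$, and so has even degree. As $d_r$ preserves primitives and has odd degree, $d_r(T)=0$. Thus $d_r$ is $S_r$-linear.

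If $d_r$ also vanishes on $E_r^1$, then $d_r=0$ by (ii). Otherwise, $r+1=2b$ for a power $b$ of $p$. Since $t_i^b=0$ for $i\le m$, the space $d_r(E_r^1)$ consists of $b$-th powers of linear combinations of $t_{m+1},\dots,t_l$. After changing these generators, we can choose a basis $\xi_1,\dots,\xi_u$ of $E_r^1$ with
$$d_r\xi_i=t_{m+i}^b\quad(i\le v),\qquad d_r\xi_i=0\quad(i>v).$$

By (ii), the square-free monomials in the $\xi_i$ form an $S_r$-basis of $E_r$. Hence $(E_r,d_r)$ is the Koszul complex of the regular sequence $t_{m+1}^b,\dots,t_{m+v}^b$ in $S_r$, tensored with the span of the square-free monomials in $\xi_{v+1},\dots,\xi_u$. Its homology is free on these monomials over
$$S_{r+1}=S_r/(t_{m+1}^b,\dots,t_{m+v}^b).$$
Each $\xi_i^2$ is zero or is a primitive of degree $2$, and so lies in $T$. This gives (i) and (ii) for $r+1$.

Each non-zero differential lowers the dimension of $E_r^1$, so $E_r=E_\infty$ for large $r$. ∎

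Filter $R$ by the subspaces $F^sR=R\cap F^s$, so that $\operatorname{gr}R\subset E_\infty$.

**Lemma 7.** *We have $\operatorname{gr}R\subset S_\infty$.*

*Proof.* By Lemma 4(a) and (S2), $\operatorname{gr}R$ is a subcoalgebra of $E_\infty$. Since $R$ has even parity, (S1) shows that $\operatorname{gr}R$ is concentrated in even degrees.

Consider its image in $E_\infty\otimes_{S_\infty}k=\Lambda(E_\infty^1)$. A non-zero element of least positive degree in this image would be a primitive of even degree, and there are none. So the image is $k$, and the statement follows from (1). ∎

The group scheme $\mathcal H$ acts on $C$, and we have just located its own coordinate ring in the part of $\operatorname{Ext}_C(k,k)$ which derivations of $C$ annihilate. This forces it to be solvable.

**Lemma 8.** *For every commutative $k$-algebra $L$, the group $\mathcal H(L)$ has derived length at most $\beta(\beta+1)$.*

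*Proof.* For a linear functional $\lambda$ on $R$, consider the operator $(\lambda\otimes1)\operatorname{Ad}^*$ on $R$. By Lemma 4(c), these operators describe the conjugation action of $\mathcal H$. By (S3), they preserve the filtration of $R$.

Let $\delta$ belong to the Lie algebra $\mathfrak h$ of $\mathcal H$. By Lemma 4(a), it acts on $C$ as a derivation with values in $\overline C$. By (S3), its operator on $\operatorname{gr}R\subset E_\infty$ is induced by the resulting endomorphism of $E_2$. Lemmas 5(b) and 7 show that this operator is zero. Thus $\mathfrak h$ raises the filtration of $R$.

Let $\phi\colon\mathcal H\to\mathcal H$ be the Frobenius homomorphism, given by $x\mapsto x^p$ on $R$, and let $\mathcal H_1$ be its kernel. The dual of the coordinate ring of $\mathcal H_1$ is the restricted enveloping algebra $u(\mathfrak h)$ [11, I.9.6]. The augmentation ideal of $u(\mathfrak h)$ is generated by $\mathfrak h$, so it too raises the filtration.

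A point of $\mathcal H_1(L)$ is an element of $u(\mathfrak h)\otimes L$ with augmentation $1$. Conjugation by such a point is therefore the identity on $\operatorname{gr}R\otimes L$. Since $\dim R\le2^\beta$, it follows from $(\star)$ that $\mathcal H_1(L)^{(\beta)}$ acts trivially on $R\otimes L$, and hence is central in $\mathcal H(L)$. So $\mathcal H_1(L)$ has derived length at most $\beta+1$.

Finally, $\overline R^{\,2^\beta}=0$, so $\phi^\beta$ is trivial. The kernels of $\phi,\phi^2,\dots,\phi^\beta$ on $\mathcal H(L)$ therefore form a normal series. The map $\phi^i$ embeds $\ker\phi^{i+1}/\ker\phi^i$ in $\mathcal H_1(L)$, and the bound follows. ∎

*Proof of Theorem 1.* Let $A$ be a finite complex and put $\Gamma=[A,X]$. For $f\in\Gamma$, define
$$\theta_f=(\mathrm{pr}_1,\operatorname{Ad}_f)\colon A\times X\longrightarrow A\times X.$$
Since $\theta_{fg}\simeq\theta_f\circ\theta_g$, the rule $f\mapsto\theta_f^*$ is a right action of $\Gamma$ on $K^*(A)\otimes K^*(X)$. It satisfies
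$$\theta_f^*(x\otimes y)=(x\otimes1)\cdot\operatorname{Ad}_f^*(y),$$
and so preserves the filtration $K^*(A)\otimes F^s$. This filtration has at most $2^\beta$ non-zero quotients.

Suppose that $f\in\Gamma^{(\beta(\beta+1))}$. By Lemmas 4(b) and 8, the point $\chi_A(f)$ is the identity. By (S3), the map $E_r\to K^*(A)\otimes E_r$ induced by $f$ is then $y\mapsto1\otimes y$ for $r=1$, and hence for $r=\infty$. So $\theta_f^*$ is the identity on the quotients of the filtration. It follows from $(\star)$ that
$$\theta_f^*=1\qquad\text{for all } f\in\Gamma^{(\beta^2+2\beta)}.$$

For such an $f$ and any $g\in\Gamma$, the class
$$fgf^{-1}=\mathrm{pr}_2\circ\theta_f\circ(1_A,g)$$
induces the same map $K^*(X)\to K^*(A)$ as $g$. By the Künneth isomorphism, the map induced by a product in $\Gamma$ depends only on the maps induced by its factors. Hence $fgf^{-1}g^{-1}$ induces the same map as $gg^{-1}$, which is zero in reduced cohomology. The classes which are zero in reduced cohomology form a subgroup of $\Gamma$. This subgroup therefore contains $\Gamma^{(d)}$, where $d=(\beta+1)^2$.

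Now take $A=X^{2^d}$. The pullback of $s_d$ to $A$ lies in $\Gamma^{(d)}$, and the quotient map $A\to X^{\wedge2^d}$ is injective on $K^*$. So $s_d$ is zero on reduced $K^*$, and hence on reduced $K(n)$-homology. ∎

*Proof of Theorem 2.* By Lemma 1, $\widetilde X$ is a simply-connected finite H-group. In particular, an integer $\beta$ as in the statement exists. Put $d=(\beta+1)^2$, and form $s_d$ for $\widetilde X$.

By Theorem 1, $s_d$ is zero in reduced $K(n)$-homology for all primes and all $1\le n\le\infty$. The Lie algebra $\pi_*(\widetilde X)\otimes\mathbb Q$ lies in odd degrees, so it is abelian, and its enveloping algebra $H_*(\widetilde X;\mathbb Q)$ is graded-commutative. Hence $s_1$ is zero in reduced rational homology, and so is $s_d$, which factors through it.

Lemma 2 now provides an integer $c$ such that $[Z,\widetilde X]^{(d)}$ is nilpotent of class at most $c$ for every $Z$. By Lemma 1, $[Z,X]^{(d+1)}$ is contained in the image of this group. In particular, $\operatorname{sol}X\le d+1+c$. ∎

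## 5 Special cases

If $Y'\to Y\to Y''$ is a homotopy fibration of H-groups and H-maps, then $[Z,Y']\to[Z,Y]\to[Z,Y'']$ is an exact sequence of groups. Consequently,
$$\operatorname{sol}Y\le\operatorname{sol}Y'+\operatorname{sol}Y''.\tag{2}$$

### 5.1 Compact Lie groups

*Proof of Theorem 3(a).* The condition is necessary because $[S^0,G]=\pi_0(G)$. For the converse, the identity component $G_0$ is homotopy solvable by Theorem 2, and we apply (2) to $G_0\to G\to\pi_0(G)$. ∎

Together with the results of Hopkins, Yagita and Rao quoted in the introduction, this gives the following.

**Corollary 1.** *A compact connected Lie group is homotopy nilpotent if its integral homology is torsion-free. Otherwise, it is homotopy solvable but not homotopy nilpotent. The second alternative holds for all five exceptional groups.* ∎

### 5.2 Gauge groups

*Proof of Theorem 3(b).* Let $P$ be a principal $G$-bundle over a finite complex $B$, and let $\mathcal G_i$ be the gauge group of its restriction to the $i$-skeleton. Then $\mathcal G_0$ is a product of copies of $G$.

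For $i\ge1$, restriction $\mathcal G_i\to\mathcal G_{i-1}$ is a homomorphism and a fibration. Its fibre is a product of copies of $\Omega^iG$, one for each $i$-cell, and is therefore homotopy commutative. Applying (2) repeatedly gives
$$\operatorname{sol}\mathcal G(P)\le\operatorname{sol}G+\dim B,$$
which is finite by part (a). ∎

When $B$ is a sphere, the same argument gives $\operatorname{sol}\mathcal G(P)\le\operatorname{sol}G+1$, whatever the bundle and the dimension.

### 5.3 Homogeneous spaces

Let $H$ be a closed connected subgroup of a compact Lie group $G$. Looping the homotopy fibration $G\to G/H\to BH$ gives $\Omega G\to\Omega(G/H)\to H$, in which $\Omega G$ is homotopy commutative. Theorem 2 and (2) therefore yield:

**Corollary 2.** *The loop space $\Omega(G/H)$ is homotopy solvable, and $\operatorname{sol}\Omega(G/H)\le\operatorname{sol}H+1$.* ∎

Whether torsion rules out homotopy nilpotency for every connected finite H-group, as it does for Lie groups, is not decided by our methods. For the nilpotency class of $S^3$, and of $p$-regular loop spaces, see [19] and [17]. For that of gauge groups, see [5].
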